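\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\CC}{\mathbb C}
\newcommand{\VV}{\mathfrak V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sll}{\mathrm{sl}}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Identities and solvability]
{Engel-like identities and solvability\\ of infinite dimensional Lie algebras}
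\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of E.~Zelmanov, a Lie algebra of characteristic zero which satisfies an Engel identity is nilpotent. We determine all identities which imply solvability: in characteristic zero these are exactly the identities which fail in $\sll_2$. Thus every variety of Lie algebras not containing $\sll_2$ is solvable. This answers a question of Bandman, Greuel, Grunewald, Kunyavski\u\i, Pfister and Plotkin on Engel-like identities. We also show that their question has a negative answer in every positive characteristic, and disprove their parallel conjectures on residually finite and profinite groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper is concerned with identities which force an arbitrary Lie algebra to be solvable. The model statement, for nilpotency, is due to E.~Zelmanov \cite{Ze} and builds on the work of A.~Kostrikin \cite{Ko}:

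\begin{theorem}\label{th:ze}
A Lie algebra over a field of characteristic zero which satisfies an identity $(\ad y)^nx\equiv 0$ is nilpotent.
\end{theorem}

In finite dimension solvability, too, is detected by Engel-like identities \cite{GKNP}, \cite{BBGKP}. The reason, in characteristic zero, is that a non-solvable finite dimensional Lie algebra contains $\sll_2$ after an extension of scalars. In infinite dimension there need not be any such subalgebra. We prove that $\sll_2$ is nevertheless the only obstruction.

\begin{theorem}\label{th:main}
Let $k$ be a field of characteristic zero, and let $f$ be a Lie polynomial over $k$ which is not an identity of $\sll_2(k)$. There is a number $m=m(f)$ such that every Lie $k$-algebra satisfying $f\equiv 0$ is solvable of derived length at most $m$.
\end{theorem}

Equivalently, a variety of Lie algebras of characteristic zero is either solvable or contains $\sll_2$. This was known for Engel varieties (Theorem \ref{th:ze}), for subvarieties of the variety generated by $\sll_2$ (Razmyslov, see \cite{Ra}), and for special varieties (Vais \cite{Va}). Mishchenko \cite{Mi3} proved it for varieties with a distributive lattice of subvarieties and for varieties satisfying the identities of the Witt algebra. To our knowledge the general case was open, even for the Engel-like identities of \cite{GKNP}. Our proof uses neither Theorem \ref{th:ze} nor sandwich elements.

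The idea is as follows. In a minimal counter-example, a dimension count gives a nonzero tensor $\sum a_i\otimes b_i$ over the free algebra which vanishes whenever it is substituted for two variables of a multilinear Lie polynomial. We regard this tensor as an equation $\sum\xi(a_i)\xi(b_i)=0$ for a linear functional $\xi$. If the equation has a nonzero solution on a perfect superalgebra of the variety, we find a proper subalgebra of finite codimension, and with it $\sll_2$. If it has none, a Nullstellensatz argument shows that polynomials symmetric in many variables vanish, and this implies solvability.

Several ingredients are borrowed. The passage to superalgebras through long rows and columns of Young diagrams comes from \cite{Ze}; for its commutative counterpart see \cite{Sn}. The bound on codimensions is due to Grishkov \cite{Gr} and Razmyslov \cite{Ra}. The principle that an algebraic relation between forms makes some combination of them decomposable is familiar from the work on Stillman's conjecture \cite{AH}, \cite{ESS}. The arguments with maximal subalgebras are classical; for superalgebras compare \cite{Ka}.

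Section \ref{sec:def} contains the definitions and the consequences of Theorem \ref{th:main}. The theorem is proved in Sections \ref{sec:perf}--\ref{sec:end}. In Section \ref{sec:p} we give counter-examples in positive characteristic and for groups.

\section{Definitions and main consequences}\label{sec:def}

Until Section \ref{sec:p} all fields have characteristic zero. Lie algebras are not assumed to be finite dimensional or finitely generated.

We write $L^{(0)}=L$ and $L^{(m+1)}=[L^{(m)},L^{(m)}]$. The ideal $L^{(m)}$ is spanned by the values of the multilinear monomial $\delta_m$, where
$$
\delta_0=x_1,\qquad
\delta_{m+1}=[\delta_m(x_1,\dots,x_{2^m}),\delta_m(x_{2^m+1},\dots,x_{2^{m+1}})].
$$
A variety is {\em solvable} if it satisfies $\delta_m\equiv0$ for some $m$. The variety generated by $L$ is denoted by $\var L$, and $W_2$ is the free Lie algebra on $x,y$.

\begin{defn}
A sequence $\overrightarrow{u}=u_1,u_2,\dots$ of elements of $W_2$ {\bf characterizes solvability} if the solvable Lie algebras are exactly those which satisfy $u_n\equiv0$ for some $n$.
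\end{defn}

\begin{examples}\label{ex:seq}
Let $e_+,e_-,h$ be the standard basis of $\sll_2$.
\begin{enumerate}
\item The sequence $\overrightarrow{v}$ of \cite{BBGKP} is given by $v_1=x$, $v_{n+1}=[v_n,[x,y]]$. We have $v_n(e_+,e_-)=(-2)^{n-1}e_+$.
\item The sequence $\overrightarrow{w}$ of \cite{GKNP} is given by
$$
w_1=[x,y],\qquad w_{n+1}=[[w_n,x],[w_n,y]].
$$
We have $w_n\in W_2^{(n)}$ and $w_n(e_+,e_-)=\lambda_nh$, where $\lambda_1=1$ and $\lambda_{n+1}=-4\lambda_n^2$.
\end{enumerate}
Thus no $v_n$ and no $w_n$ is an identity of $\sll_2$.
\end{examples}

The following is Problem 1.4 of \cite{BGGKPP}.

\begin{problem}\label{pr:main}
Let a Lie algebra over an arbitrary field satisfy $w_n\equiv0$. Must it be locally solvable? In characteristic zero, must it be solvable?
\end{problem}

The first question is settled in Example \ref{ex:p}. The second is settled by the next corollary, which removes the restriction on the dimension from \cite[Prop.~2.9]{BBGKP} in characteristic zero.

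\begin{corollary}\label{cor:seq}
A sequence $\overrightarrow{u}$ characterizes solvability if and only if

{\rm (i)} each $W_2^{(m)}$ contains some $u_n$;

{\rm (ii)} no $u_n$ is an identity of $\sll_2$.

\noindent In particular, $\overrightarrow{w}$ characterizes solvability. A Lie algebra satisfying $w_n\equiv0$ or $v_n\equiv0$ is solvable of derived length bounded in terms of $n$.
\end{corollary}

\begin{proof}
For necessity consider $W_2/W_2^{(m)}$ and $\sll_2$. Conversely, by (i) every solvable algebra satisfies some $u_n\equiv0$. The remaining assertions follow from Theorem \ref{th:main} and Examples \ref{ex:seq}.
\end{proof}

The radical of an arbitrary Lie algebra is then described by a uniform version of the totally $\overrightarrow{w}$-Engel elements suggested in \cite[Sect.~3]{BBGKP}.

\begin{corollary}
Let $y\in L$, and let $I$ be the ideal generated by $y$. Then $y$ belongs to the sum of all solvable ideals of $L$ if and only if there is $n$ such that $w_n(x,z)=0$ for all $x\in L$, $z\in I$.
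\end{corollary}

\begin{proof}
The first condition says that $I$ is solvable. It implies the second because $w_n(x,z)\in I^{(n-1)}$. For the converse apply Corollary \ref{cor:seq} to $I$.
\end{proof}

Since $w_n\in W_2^{(n)}$, we also get an analogue of Thompson's two-generator criterion for finite solvable groups.

\begin{corollary}
If all two-generator subalgebras of $L$ are solvable of derived length at most $n$, then $L$ is solvable of derived length bounded in terms of $n$. In particular, every locally solvable variety is solvable. \qed
\end{corollary}

The $n$th {\em codimension} of a variety is the dimension of the space of multilinear elements in $x_1,\dots,x_n$ of its free algebra. A variety has {\em almost polynomial growth} if its codimensions are not polynomially bounded, while those of each proper subvariety are. Mishchenko showed that there are exactly four solvable varieties of this kind, and $\var\sll_2$ is known to be a fifth example; see \cite{Mi1}, \cite{Mi2}. By Theorem \ref{th:main} every non-solvable variety contains $\var\sll_2$, so the list is complete.

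\begin{corollary}
The variety $\var\sll_2$ is the only minimal non-solvable variety and the only non-solvable variety of almost polynomial growth. There are exactly five varieties of Lie algebras of almost polynomial growth. \qed
\end{corollary}

\begin{remark}
A solvable Lie algebra of characteristic zero with an Engel identity is nilpotent, by an elementary theorem of Higgins \cite{Hi}. So Theorem \ref{th:main} contains Theorem \ref{th:ze}. Our argument gives no explicit bound for $m(f)$.
\end{remark}

\section{Case of perfect superalgebras}\label{sec:perf}

In this section $K$ is an algebraically closed field, and $f_0$ is a multilinear Lie polynomial which is not an identity of $\sll_2(K)$. We begin with ordinary Lie algebras.

\begin{lemma}\label{lem:even}
Let $E$ be a Lie $K$-algebra satisfying $f_0\equiv0$.

{\rm (i)} Every nonzero finite dimensional $E$-module has an invariant line.

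{\rm (ii)} If $H$ is a proper subalgebra of finite codimension, then there is a nonzero linear functional on $E$ which vanishes on $[E,E]$ and on the set $\{a\in H:[a,E]\subseteq H\}$.
\end{lemma}

\begin{proof}
(i) The image of $E$ in the endomorphisms of the module does not contain $\sll_2$. It is therefore solvable by Levi's theorem, and Lie's theorem applies.

(ii) Enlarging $H$, we may assume that it is maximal. By (i), applied to the $H$-module $E/H$, there is $e\notin H$ such that $Ke+H$ is a subalgebra. Hence $E=Ke\oplus H$. Consider the standard filtration
$$
E_i=E\ \ (i<0),\qquad E_0=H,\qquad
E_{i+1}=\{a\in E_i:[a,E]\subseteq E_i\}\ \ (i\ge0).
$$
It satisfies $[E_i,E_j]\subseteq E_{i+j}$, and the graded algebra $\gr E$ inherits the multilinear identity $f_0\equiv0$. Let $\bar e\in\gr_{-1}E$ be the class of $e$. For $i\geq0$ the map $\ad\bar e\colon\gr_iE\to\gr_{i-1}E$ is injective, so all components have dimension at most one.

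Suppose that $0\ne b\in\gr_1E$. Then $h=[\bar e,b]\ne0$, $[h,\bar e]=c\bar e$ with $c\neq0$, and $[h,b]=c'b$. From $0=[h,h]=(c+c')h$ we get $c'=-c$. So $\bar e,h,b$ span a copy of $\sll_2$, which is impossible. Thus $E_1=E_2$, that is, $E_1$ is an ideal. The algebra $E/E_1$ has dimension one or two, and hence has a nonzero functional vanishing on commutators.
\end{proof}

For the rest of the section, $L=L_\ev\oplus L_\od$ is a Lie superalgebra over $K$ such that
\begin{equation}\label{eq:perf}
L=[L,L],\qquad L_\ev\text{ satisfies }f_0\equiv0 .
\end{equation}
Subalgebras are always graded, and $L^*$ is the space of all linear functionals on $L$.

\begin{proposition}\label{prop:codim}
The superalgebra $L$ has no proper subalgebra of finite codimension. If $\xi\in L^*$ and the bilinear form $\xi([x,y])$ has finite rank, then $\xi=0$.
\end{proposition}

\begin{proof}
For an even or odd functional $\xi$ put $L^\xi=\{a\in L:\xi([a,L])=0\}$. This is a subalgebra by the Jacobi identity, and it is proper if $\xi\ne0$ because $L$ is perfect. If $\xi([x,y])$ has finite rank, then so do the forms given by the even and odd parts of $\xi$. Hence the second assertion follows from the first.

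Let $H$ be a proper subalgebra of finite codimension.

{\em Case} 1: $H\supseteq L_\ev$. We may assume $H$ maximal. By Lemma \ref{lem:even}(i) there is an odd $e\notin H$ with $[L_\ev,e]\subseteq Ke+H$. Brackets of odd elements lie in $H$, so $Ke+H$ is a subalgebra and equals $L$. Let $\pi$ be a functional with kernel $H$. There is a functional $\lambda$ on $L_\ev$, vanishing on $[L_\ev,L_\ev]$, such that
$$
\pi([a,y])=\lambda(a)\pi(y)\qquad(a\in L_\ev,\ y\in L_\od).
$$
For odd $y$ we have $[[y,y],y]=0$, whence $\lambda([y,y])\pi(y)=0$. The quadratic form $\lambda([y,y])$ on $L_\od$ thus vanishes outside a hyperplane, and so it vanishes identically. By polarization $\lambda([L_\od,L_\od])=0$. Since $L$ is perfect, $\lambda=0$. Then $\pi$ vanishes on $[L_\ev,L_\od]=L_\od$, a contradiction.

{\em Case} 2: $H_\ev\ne L_\ev$. Let $\chi$ be the functional given by Lemma \ref{lem:even}(ii) for $H_\ev\subset L_\ev$, extended by zero on $L_\od$. Let $H_1$ be the kernel of the action of $H$ on $L/H$, and $H_2$ the kernel of the action of $H_1$ on $L/H_1$. Both are subalgebras of finite codimension. We have $\chi(H_1)=0$ and $[H_2,L]\subseteq H_1$, so $L^\chi\supseteq H_2$. Also $L^\chi\supseteq L_\ev$. Thus $L^\chi$ is a subalgebra of the kind excluded in Case 1.
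\end{proof}

\begin{defn}
A multilinear form on $L$ is {\bf decomposable} if it is a finite sum of products $\alpha\beta$, where $\alpha$ and $\beta$ are multilinear forms in two complementary non-empty sets of variables. These sets may vary from one summand to another.
\end{defn}

These are the forms of finite partition rank. A linear form is decomposable only if it is zero.

\begin{proposition}\label{prop:dec}
If $\xi\in L^*$ and the form $\xi\circ\delta_m$ is decomposable for some $m$, then $\xi=0$.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. The assertion for $m$ says that $\eta\mapsto\eta\circ\delta_m$ embeds $L^*$ into the space of $2^m$-linear forms modulo decomposable ones. So there is a linear map $\rho$ from the space of $2^m$-linear forms to $L^*$ which kills the decomposable forms and satisfies $\rho(\eta\circ\delta_m)=\eta$.

Let $\Phi(X,Y)$ be a multilinear form in two groups $X$, $Y$ of $2^m$ variables each. Applying $\rho$ with respect to $X$, for fixed values of $Y$, we get a multilinear form $\Phi'(x,Y)$. Applying $\rho$ to $\Phi'$ with respect to $Y$, for fixed $x$, we get a bilinear form $\Phi''(x,y)$. It depends linearly on $\Phi$. For
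$$
\Phi=\xi\circ\delta_{m+1}=\xi([\delta_m(X),\delta_m(Y)])
$$
we have $\Phi''(x,y)=\xi([x,y])$.

Now let $\Phi=\alpha\beta$ be a product as in the definition. If both factors involve variables from $X$, then $\Phi'=0$. Otherwise we may write $\Phi=\alpha(X,Y_1)\beta(Y_2)$ with $Y_2\ne\emptyset$, and then $\Phi'=\alpha'(x,Y_1)\beta(Y_2)$. If $Y_1\ne\emptyset$, then $\Phi''=0$. If $Y_1=\emptyset$, then $\Phi''$ has rank at most one.

Therefore, if $\xi\circ\delta_{m+1}$ is decomposable, $\xi([x,y])$ has finite rank, and $\xi=0$ by Proposition \ref{prop:codim}.
\end{proof}

\section{Minimal counter-example. Reduction theorem}\label{sec:red}

Suppose that Theorem \ref{th:main} fails for $f$. In characteristic zero $f\equiv 0$ is equivalent to a set of multilinear identities. One of them, $f_0\equiv 0$, fails in $\sll_2$, and it does not imply any $\delta_m\equiv0$.

The consequences of a multilinear polynomial $g(x_1,\dots,x_n)$ are the linear combinations of the elements $g(u_1,\dots,u_n)$, where the $u_i$ are monomials. Indeed, their span is an ideal because each $\ad z$ is a derivation. So whether $\delta_m$ follows from given multilinear polynomials is a question of linear dependence, and the answer does not change under extension of the field. The field generated by the coefficients of $f_0$ embeds into $\CC$. We may therefore assume that $k=\CC$. Note that $f_0$ takes a nonzero value on basis elements, and so fails in $\sll_2(K)$ for every field $K\supseteq\CC$.

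By Zorn's lemma there is a maximal ideal of identities containing $f_0$ and none of the $\delta_m$. Let $\VV$ be the corresponding variety. It is not solvable, but all its proper subvarieties are. Let $F$ be the free algebra of $\VV$ on $x_1,x_2,\dots$. For a finite set $X$ of variables let $P(X)\subset F$ be the space of multilinear elements in $X$, and put $P(n)=P(\{x_1,\dots,x_n\})$. This notation is kept until the end of Section \ref{sec:end}.

\begin{lemma}\label{lem:min}
{\rm (i)} For every $m$, each identity of the algebra $F^{(m)}$ holds in $\VV$.

{\rm (ii)} Let $K\supseteq\CC$ be a field and $0\ne g\in P(n)\otimes K$. Then some $\delta_m\in P(2^m)\otimes K$ is a linear combination of elements $g(u_1,\dots,u_n)$, where the $u_i$ are multilinear monomials whose sets of variables form a partition of $\{x_1,\dots,x_{2^m}\}$.
\end{lemma}

\begin{proof}
(i) The subvariety $\var F^{(m)}$ of $\VV$ is not solvable, so it equals $\VV$.

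(ii) For $K=\CC$ this says that the proper subvariety defined by $g$ is solvable. In general, choose a countable subfield $k_0\subset\CC$ over which the spaces of multilinear identities of $\VV$ are defined. Represent $g$ by a Lie polynomial over a finitely generated extension $k_1\subseteq K$ of $k_0$. The field $k_1$ embeds into $\CC$ over $k_0$. The image of $g$ is again not an identity of $\VV$, so the required linear dependence holds for this image, and hence for $g$.
\end{proof}

For a finite set $A$ let $\Sigma_A$ be its symmetric group, and put
$$
e_A^+=\sum_{\sigma\in\Sigma_A}\sigma,\qquad
e_A^-=\sum_{\sigma\in\Sigma_A}\operatorname{sgn}(\sigma)\sigma .
$$
For $\eps\in\{+,-\}^N$ put $e_A^\eps=e_A^{\eps_1}\otimes\dots\otimes e_A^{\eps_N}$, an element of the group algebra of the direct power $\Sigma_A^N$. If $A=\{1,\dots,t\}$, we write $\Sigma_t$ and $e_t^\eps$.

\begin{lemma}[{cf.\ \cite{Ze}}]\label{lem:young}
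For any $N$ and $t$ there is $n$ with the following property. If $v$ is a nonzero vector of a $\CC[\Sigma_n^N]$-module, then $e_A^\eps v\ne0$ for some $\eps$ and some $t$-element set $A\subseteq\{1,\dots,n\}$.
\end{lemma}

\begin{proof}
For $N=1$ take $n=t^2$. A Young diagram with $n$ boxes has a row or a column of length at least $t$. By the branching rule, no irreducible $\Sigma_n$-module is killed by both $e_t^+$ and $e_t^-$. The left ideal generated by all $e_A^\pm$ with $|A|=t$ is two-sided, since this set is closed under conjugation. Hence it contains $1$, and the assertion follows.

For $N>1$ apply the induction hypothesis to the first $N-1$ factors, with $t^2$ in place of $t$. We get a set $A'$ of size $t^2$ and a nonzero vector $e_{A'}^{\eps'}v$. Apply the case $N=1$ to this vector and to the subgroup $\Sigma_{A'}$ of the last factor. The resulting set $A\subseteq A'$ works, because $e_{A'}^{\eps'}$ is a left multiple of $e_A^{\eps'}$.
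\end{proof}

We evaluate multilinear expressions on homogeneous elements of a superalgebra by the {\em sign rule}: each monomial is multiplied by the sign of the permutation in which it lists the variables that receive odd values. A Lie superalgebra $L$ over a field $K\supseteq\CC$ is a {\em $\VV$-superalgebra} if all multilinear identities of $\VV$ hold in $L$ in this sense. Then $L_\ev$ satisfies $f_0\equiv0$, and each $g\in P(X)\otimes K$ defines a multilinear map on $L$.

Let $S(F)=\bigoplus_d S^d(F)$ be the symmetric algebra of the vector space $F$. The space of elements of $S^d(F)$ which are multilinear in $X$ is
\begin{equation}\label{eq:part}
\bigoplus P(X_1)\otimes\dots\otimes P(X_d),
\end{equation}
the sum being taken over the unordered partitions of $X$ into $d$ non-empty blocks. Let $\xi$ be an even linear map from a $\VV$-superalgebra $L$ to a supercommutative algebra, for example to the ground field. Then each element $\phi$ of \eqref{eq:part} defines a multilinear map $\phi^\xi$ on $L$. Namely,
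$$
(g_1\cdots g_d)^\xi=\pm\,\xi(g_1)\cdots\xi(g_d),
$$
with the sign given by the sign rule.

\begin{theorem}\label{th:red}
Let $\phi\in S^d(F)$, $d\ge1$, be a nonzero multilinear element. Let $J$ be the ideal of $S(F)$ generated by the images of $\phi$ under all endomorphisms of $F$. Then there are $m$ and $s$ such that
$$
u_1u_2\cdots u_s\in J\qquad\text{for all }u_1,\dots,u_s\in F^{(m)}.
$$
\end{theorem}

\begin{proof}
Assume the contrary. The ideal $J$ is homogeneous in each variable and invariant under endomorphisms of $F$. Put $B=S(F)/J$, and let $B(n)$ be its multilinear component in $x_1,\dots,x_n$.

{\em Step} 1. {\em For each $m$ there are an algebraically closed field $K_m\supseteq\CC$, a $\VV$-superalgebra $L_m$ over $K_m$, and an even functional $\xi_m$ on $L_m$ such that $\phi^{\xi_m}=0$ and $\xi_m\circ\delta_m\ne0$.}

Put $N=2^m$. Taking distinct variables $x_{ij}$, consider
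$$
\Pi_n=\prod_{j=1}^n\delta_m(x_{1j},\dots,x_{Nj})\in B(Nn).
$$
By our assumption $\Pi_n\ne0$ for all $n$. Let the $i$th factor of $\Sigma_n^N$ permute $x_{i1},\dots,x_{in}$. The operator $e_A^\eps$ affects only the factors of $\Pi_n$ with $j\in A$. So Lemma \ref{lem:young} shows that for each $t$ we have $e_t^\eps\Pi_t\ne0$ for some $\eps$. Fix an $\eps$ which occurs for infinitely many $t$.

Let $V$ be the superspace with basis $y_1,\dots,y_N$, where $y_i$ is even if $\eps_i=+$ and odd otherwise. Let $\Sigma_n$ act on $V^{\otimes n}$ by the sign rule, and form the sums of coinvariants
$$
\widetilde F=\bigoplus_{n\ge1}\bigl(P(n)\otimes V^{\otimes n}\bigr)_{\Sigma_n},\qquad
\widetilde B=\bigoplus_{n\ge0}\bigl(B(n)\otimes V^{\otimes n}\bigr)_{\Sigma_n}.
$$
The bracket of $F$ and the product of $B$ induce operations on these spaces: one renumbers the variables of the second argument and concatenates the tensors. The natural map $F\to B$ induces an even linear map $\iota\colon\widetilde F\to\widetilde B$. Multilinear relations valid in $F$ and $B$ remain valid, with the sign rule. Thus $\widetilde F$ is a $\VV$-superalgebra, $\widetilde B$ is associative and supercommutative, and $\phi^\iota=0$.

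Put $b=\iota(\delta_m(y_1,\dots,y_N))$. Then $b^t$ is the class of $\Pi_t\otimes\mathbf y$, where $\mathbf y=(y_1\otimes\dots\otimes y_N)^{\otimes t}$. The stabilizer of the line $\CC\mathbf y$ in $\Sigma_{Nt}$ is $\Sigma_t^N$. Its $i$th factor acts on this line trivially if $\eps_i=+$, and by the sign if $\eps_i=-$. Hence the coefficient of the basis tensor $\mathbf y$ in $\sum_{\sigma\in\Sigma_{Nt}}\sigma(\Pi_t\otimes\mathbf y)$ is $e_t^\eps\Pi_t$. So $b^t\neq0$ for infinitely many $t$, and $b$ is not nilpotent.

The odd elements of $\widetilde B$ generate a nil ideal with commutative quotient. There is therefore a homomorphism from $\widetilde B$ to an algebraically closed field $K_m\supseteq\CC$ which kills the odd elements but not $b$. Compose it with $\iota$ and extend $K_m$-linearly to $L_m=\widetilde F\otimes K_m$. This gives $\xi_m$.

{\em Step} 2. {\em There are an algebraically closed field $K\supseteq\CC$, a perfect $\VV$-superalgebra $L$ over $K$, and a nonzero even functional $\xi$ on $L$ such that $\phi^\xi=0$.}

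Choose a value of $\delta_m$ on homogeneous elements of $L_m$ which is not killed by $\xi_m$. Its subcommutators are homogeneous elements $a_\omega^m$, indexed by the binary words $\omega$ of length at most $m$, such that
$$
\xi_m(a^m_\emptyset)\ne0,\qquad a^m_\omega=[a^m_{\omega0},a^m_{\omega1}]\quad(|\omega|<m).
$$
Take the ultraproduct of the triples $(K_m,L_m,\xi_m)$ over a non-principal ultrafilter. It consists of an algebraically closed field $K$, a $\VV$-superalgebra over $K$, and an even functional $\xi$ with $\phi^\xi=0$. Every binary word $\omega$ now defines a homogeneous element $a_\omega$, and $a_\omega=[a_{\omega0},a_{\omega1}]$. The subalgebra $L$ generated by these elements is perfect, and $\xi(a_\emptyset)\ne0$.

{\em Step} 3. {\em For no nonzero $g\in P(X)\otimes K$ is the form $\xi\circ g$ on $L$ decomposable.}

A decomposable form remains decomposable when its variables are replaced with multilinear monomials in disjoint sets of variables. It also remains decomposable when multiplied by a sign depending on the parities of the arguments, as one sees by composing with the projections onto $L_\ev$ and $L_\od$. So if $\xi\circ g$ were decomposable, then some $\xi\circ\delta_m$ would be, by Lemma \ref{lem:min}(ii). As $L$ satisfies \eqref{eq:perf}, this contradicts Proposition \ref{prop:dec}.

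{\em Step} 4. {\em We have $\psi^\xi\ne0$ on $L$ for every $d$ and every nonzero multilinear $\psi\in S^d(F)$.}

We use induction on $d$. For $d=0$ the element $\psi$ is a nonzero constant. Let $d\geq1$ and decompose $\psi$ according to \eqref{eq:part}. Among the blocks of the partitions which occur, choose a block $Y$ of the largest size. Number the variables so that those of $Y$ come first, and write
$$
\psi=\sum_i g_i\psi_i+\psi'.
$$
Here the $g_i$ form a basis of $P(Y)$, the $\psi_i\in S^{d-1}(F)$ are multilinear in the other variables and not all zero, and $Y$ is not a block of any partition occurring in $\psi'$. By the choice of $Y$, each of the latter partitions has at least two blocks meeting $Y$.

By induction, we can give homogeneous values to the variables outside $Y$ so that the resulting scalars $\lambda_i=\psi_i^\xi$ are not all zero. Then $(\psi')^\xi$ becomes a decomposable form in $Y$. If $\psi^\xi=0$, this form equals $-\xi\circ\sum\lambda_ig_i$, contrary to Step 3.

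Steps 2 and 4 contradict each other, and the theorem follows.
\end{proof}

\section{Growth of codimensions. End of the proof}\label{sec:end}

We shall apply Theorem \ref{th:red} twice. Recall that for any chosen variable $x_j$, the multilinear Lie polynomials in $x_1,\dots,x_{n+1}$ are spanned by the multilinear monomials
\begin{equation}\label{eq:span}
\ad x_{i_1}\cdots\ad x_{i_n}(x_j).
\end{equation}
Let $r+1$ be the least degree of a non-trivial identity of $\VV$. Linearizing it and renumbering the variables, we obtain an associative polynomial
$$
q=x_1\cdots x_r-\sum_{\sigma\ne1}\alpha_\sigma x_{\sigma(1)}\cdots x_{\sigma(r)}
$$
such that
\begin{equation}\label{eq:weak}
q(\ad u_1,\dots,\ad u_r)=0\qquad\text{for all }u_1,\dots,u_r\in F.
\end{equation}

Put $c_n=\dim P(n)$. The next lemma is the theorem of Grishkov and Razmyslov \cite{Gr}, \cite{Ra}; see \cite{Pe} for sharper bounds. We include a proof for completeness.

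\begin{lemma}\label{lem:growth}
The series $\sum c_nz^n/n!$ converges for all $z\in\CC$.
\end{lemma}

\begin{proof}
Call a non-empty word in distinct natural numbers {\em regular} if its first letter is the largest. Call a word {\em $j$-divided} if it contains $j$ consecutive regular subwords $p_1\cdots p_j$ with decreasing first letters. Let $a_j(n)$ be the number of permutations of $1,\dots,n$ which are not $j$-divided.

If $p$ is regular, the associative expansion of the left-normed commutator $[p]$ consists of $p$ and of lexicographically smaller words. Substituting $[p_1],\dots,[p_r]$ in \eqref{eq:weak}, we see that a monomial \eqref{eq:span} with an $r$-divided word $i_1\cdots i_n$ is a combination of monomials with smaller words. Hence $c_{n+1}\le a_r(n)$.

Put $A_j(z)=\sum_{n\geq0} a_j(n)z^n/n!$, so that $A_1=1$. Cut a permutation in front of each left-to-right maximum. The pieces are regular words with increasing first letters, so the permutation is determined by the set of its pieces. If a piece is $j$-divided after its first letter is deleted, then the piece itself is $(j+1)$-divided. By the exponential formula, the coefficients of $A_{j+1}(z)$ are therefore bounded by those of $\exp\bigl(\int_0^zA_j(\zeta)\,d\zeta\bigr)$. So all the $A_j$ are entire.
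\end{proof}

\begin{defn}
Let $\tau=\sum_i a_i\otimes b_i\in F\otimes F$ be multilinear in $x_1,\dots,x_n$. For $j\ge0$ the $j$th {\bf contraction} of $\tau$ is
$$
\mu_j(\tau)=\sum_i\,[a_i,\ \ad x_{n+1}\cdots\ad x_{n+j}(b_i)]\in P(n+j).
$$
\end{defn}

\begin{lemma}\label{lem:short}
There is $s\geq1$ such that, for every multilinear tensor $\tau$, the equalities $\mu_0(\tau)=\dots=\mu_{s-1}(\tau)=0$ imply that $\mu_j(\tau)=0$ for all $j$.
\end{lemma}

\begin{proof}
Let $U_0\subset U_1\subset\cdots$ be the Poincar\'e--Birkhoff--Witt filtration of the enveloping algebra $U(F)$, so that $\gr U(F)=S(F)$. Let $I\subset U(F)$ be the kernel of the adjoint representation. Since $\VV$ has no non-trivial identities of degree at most $r$, the element $q$ is nonzero in $U(F)$. Let $q\in U_d\setminus U_{d-1}$, and let $\phi\in S^d(F)$ be its class. This is a nonzero multilinear element, and $d\ge1$.

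By \eqref{eq:weak}, every endomorphism of $F$ takes $q$ into $I\cap U_d$, and hence takes $\phi$ into the ideal $\gr I$. Theorem \ref{th:red} gives $m$ and $s$ such that $u_1\cdots u_s\in\gr I$ for all $u_i\in F^{(m)}$. This means that $\ad u_1\cdots\ad u_s$ is a linear combination of products of fewer than $s$ operators $\ad z$, $z\in F$.

Let $j\ge s$, and suppose that $\mu_i(\tau)=0$ for all $i<j$. By the previous paragraph, $\mu_j(\tau)$ becomes zero when $x_{n+1},\dots,x_{n+j}$ are replaced with copies of $\delta_m$ in disjoint sets of new variables. So $\mu_j(\tau)$ is an identity of $F^{(m)}$, and $\mu_j(\tau)=0$ by Lemma \ref{lem:min}(i).
\end{proof}

\begin{lemma}\label{lem:tensor}
There is a nonzero symmetric multilinear tensor $\tau\in F\otimes F$ all of whose contractions are zero.
\end{lemma}

\begin{proof}
Suppose not, and take $s$ from Lemma \ref{lem:short}. Consider the symmetric tensors in $\bigoplus P(X)\otimes P(Y)$, where $X$ runs over the $n$-element subsets of $\{x_1,\dots,x_{2n}\}$ and $Y$ is the complement of $X$. The map $(\mu_0,\dots,\mu_{s-1})$ is injective on this space. Hence
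$$
\frac12\binom{2n}{n}c_n^2\le c_{2n}+c_{2n+1}+\dots+c_{2n+s-1}.
$$
Put $\gamma_n=c_n/n!$. For every $n$ we get an $n'$ such that
$$
2n\le n'\le 2n+s-1,\qquad \gamma_{n'}\ge\frac{\gamma_n^2}{2s\,(n')^s}.
$$
Put $n_0=1$ and $n_{i+1}=n_i'$. Then $\gamma_{n_0}=1$ and $2^i\le n_i\le 2^is-(s-1)$. Consequently,
$$
2^{-i}\log\gamma_{n_i}\ge-\sum_{l=1}^\infty2^{-l}\log\bigl(2s(2^ls)^s\bigr)=-C,
$$
where $0<C<\infty$. Thus $\gamma_{n_i}\ge e^{-C2^i}\geq e^{-Cn_i}$ for all $i$. This contradicts Lemma \ref{lem:growth}.
\end{proof}

\begin{proposition}\label{prop:sym}
There is $t$ such that every multilinear element of $F$ which is symmetric in $t$ of its variables is zero.
\end{proposition}

\begin{proof}
Let $\tau=\sum a_i\otimes b_i$ be as in Lemma \ref{lem:tensor}. Since $\tau$ is symmetric, $\phi=\sum a_ib_i$ is a nonzero element of $S^2(F)$. Let $J$ be the corresponding ideal. By Theorem \ref{th:red} there are $m$ and $t\ge2$ such that $J$ contains all products of $t$ elements of $F^{(m)}$.

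Let $g\in P(n)$ be symmetric in $x_1,\dots,x_t$. By \eqref{eq:span} with $j=2$, it is a linear combination of elements $D'[x_1,Dx_2]$, where $D$ and $D'$ are products, possibly empty, of the operators $\ad x_l$ with $l\ge3$. All contractions of $\tau$ are identities of $F$. Hence
\begin{equation}\label{eq:kill}
\sum_i g(\theta a_i,\theta b_i,z_3,\dots,z_n)=0
\end{equation}
for every endomorphism $\theta$ of $F$ and all $z_3,\dots,z_n\in F$.

Fix $z_{t+1},\dots,z_n\in F$. By symmetry, $g$ defines a linear map
$$
S^t(F)\to F,\qquad z_1\cdots z_t\mapsto g(z_1,\dots,z_n).
$$
The space $J\cap S^t(F)$ is spanned by the products $\theta(\phi)z_3\cdots z_t$, so by \eqref{eq:kill} it lies in the kernel of this map. Thus $g$ is an identity of $F^{(m)}$, and $g=0$ by Lemma \ref{lem:min}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $t$ from Proposition \ref{prop:sym}, and take $n$ from Lemma \ref{lem:young} for this $t$ and $N=2$. Let $\kappa(z_1,\dots,z_n)$ be the left-normed commutator, and put
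$$
g=\kappa([x_1,y_1],\dots,[x_n,y_n]),
$$
where the $x_i,y_i$ are distinct free generators of $F$. Since $F$ is not solvable, $[F,F]$ is not nilpotent, and so $g\ne0$.

Let the two factors of $\Sigma_n\times\Sigma_n$ permute the $x_i$ and the $y_i$, respectively. We have $(e_A^{\eps_1}\otimes e_A^{\eps_2})g\ne0$ for some signs and some set $A$ of size $t$. By Proposition \ref{prop:sym} neither sign is $+$. But
$$
e_A^-\otimes e_A^-=(1\otimes e_A^-)\sum_{\sigma\in\Sigma_A}\sigma\otimes\sigma,
$$
and
$$
\sum_{\sigma\in\Sigma_A}(\sigma\otimes\sigma)g=(e_A^+\kappa)([x_1,y_1],\dots,[x_n,y_n])=0,
$$
again by Proposition \ref{prop:sym}. This contradiction shows that the variety $\VV$ does not exist.
\end{proof}

\section{Case of positive characteristic. Group case}\label{sec:p}

\begin{remark}
By Theorem \ref{th:main} over $\mathbb Q$, some $\delta_m$ is a rational combination of substitution instances of the complete linearization of $w_n$. Clearing denominators, we get positive integers $m$ and $M$, depending only on $n$, such that $M\cdot L^{(m)}=0$ for every Lie ring $L$ satisfying $w_n\equiv0$. So $w_n\equiv0$ implies solvability in every characteristic which is large compared with $n$.
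\end{remark}

If instead the characteristic is fixed, even local solvability fails. This answers the first question of Problem \ref{pr:main}. In the next two examples $k$ is any field of characteristic $p>0$, and $\fg$ is a simple Lie $k$-algebra of finite dimension $d$, say $\sll_2$ for $p>2$ and $\sll_3$ for $p=2$.

\begin{example}\label{ex:p}
Let $A$ be the ideal of elements without constant term in $k[t_0,t_1,\dots]/(t_0^p,t_1^p,\dots)$, and let $\partial$ be the derivation with $\partial t_i=t_{i+1}$. Put
$$
L=k\partial\ltimes(\fg\otimes A).
$$
This algebra is generated by $\partial$ and $\fg\otimes t_0$, so it is finitely generated. It is not solvable, because $(\fg\otimes A)^{(m)}=\fg\otimes A^{2^m}\neq0$.

We claim that $L$ satisfies $w_n\equiv0$ as soon as $2^{n-1}>2d(n+1)(p-1)$. Let $x,y\in L$. Their components in $\fg\otimes A$ have altogether $2d$ coordinates with respect to a basis of $\fg$. Let $A_n$ be the subalgebra of $A$ generated by the derivatives of orders $0,\dots,n$ of these coordinates. Then $[x,y]\in\fg\otimes A_1$, and both $\ad x$ and $\ad y$ map $\fg\otimes A_n^j$ into $\fg\otimes A_{n+1}^j$. By induction,
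$$
w_n(x,y)\in\fg\otimes A_n^{2^{n-1}}.
$$
The commutative algebra $A_n$ has $2d(n+1)$ generators, and the $p$th power of each is zero. The claim follows.
\end{example}

In positive characteristic the solvable radical cannot be described by any two-variable sequence, even in finite dimension. Thus \cite[Conj.~2.13]{BBGKP} fails over such fields. One of the standard semisimple modular Lie algebras shows this.

\begin{example}
Suppose that, in every finite dimensional Lie $k$-algebra, $y$ lies in the solvable radical if and only if for each $x$ there is $n$ with $u_n(x,y)=0$. Put $O=k[t_1,t_2]/(t_1^p,t_2^p)$, let $\partial_1,\partial_2$ be the partial derivatives, and let
$$
L=(k\partial_1+k\partial_2)\ltimes(\fg\otimes O),\qquad
y=a\otimes t_1^{p-1}t_2^{p-1},\quad 0\ne a\in\fg .
$$
The ideal generated by $y$ contains $\fg\otimes1$, so $y$ is not in the radical of $L$. On the other hand, let $x\in L$. Its component in $k\partial_1+k\partial_2$ kills a nonzero linear form $\ell$ in $t_1,t_2$. The nilpotent subalgebra $\fg\otimes\ell O$ contains $y$ and is normalized by $x$. So $x$ and $y$ generate a solvable algebra, and $u_n(x,y)=0$ for some $n$. This is a contradiction.
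\end{example}

We turn to groups. Let $F_2$ be the free group on $x,y$, and let $N$ be the normal closure of $z$ in the free group on $x,y,z$. Consider a sequence
\begin{equation}\label{eq:rec}
u_1\in F_2,\qquad u_{n+1}=f(x,y,u_n),\qquad\text{where } f\in[N,N].
\end{equation}
The sequences of \cite{BGGKPP} and \cite{BWW}, which characterize finite solvable groups, are of this form. The first is given by $u_1=x^{-2}y^{-1}x$ and $f=[xzx^{-1},yzy^{-1}]$. The group version of $\overrightarrow{w}$ is of this form too.

Conjecture 1.9 of \cite{BGGKPP} states that a residually finite group satisfying an identity of the first of these sequences is locally solvable. Conjecture 1.11 there states the same for profinite groups, even with $n$ depending on $x$ and $y$. Both are false, and no other choice of \eqref{eq:rec} repairs them.

\begin{theorem}
There is a non-solvable two-generator subgroup $G$ of a pro-$2$ group $\widehat G$ such that, for every sequence \eqref{eq:rec}, the group $\widehat G$ satisfies $u_n\equiv1$ for some $n$.
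\end{theorem}

Groups of exponent four were used by de Cornulier and Mann \cite{CM} to construct finitely generated residually finite groups which satisfy a law and are not virtually solvable. What we add is that they also yield the laws \eqref{eq:rec}.

\begin{proof}
We use three facts on the free Burnside groups $B(d,4)$, see \cite[Ch.~6]{VL}. They are finite (Sanov), their nilpotency class is at most $3d$ (Gupta and Newman), and their derived lengths are unbounded (Razmyslov).

Let $F_2'$ be the commutator subgroup of $F_2$, and put $\Gamma=F_2/(F_2')^4$. Let $\widehat G$ be the pro-$2$ completion of $\Gamma$, and $G$ the image of $\Gamma$ in $\widehat G$. The subgroup $N_j=F_2'F_2^{2^j}$ has index $4^j$ in $F_2$ and is free of rank $4^j+1$. So $F_2/N_j^4$ is a finite $2$-group which is a quotient of $G$ and contains $B(4^j+1,4)$. Hence $G$ is not solvable.

Now take a sequence \eqref{eq:rec}. Choose $l$ so that $f$ lies in the commutator subgroup of the group generated by the elements $gzg^{-1}$, where $g\in F_2$ has length $|g|\le l$. Let $C_n$ be the subgroup generated by the elements $gu_2g^{-1}$ with $|g|\le ln$. By induction, $u_{n+2}$ lies in the $n$th derived subgroup of $C_n$, and so in the $2^n$th term of its lower central series.

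The group $F_2'$ is the fundamental group of the square grid on $\mathbb Z^2$, and $u_2\in F_2'$. The generators of $C_n$ are loops inside the square $[-R,R]^2$, where $R=ln+|u_2|$. Thus $C_n$ lies in a subgroup of $F_2'$ with $4R^2$ generators. The image of that subgroup in $\Gamma$ has exponent dividing four, and hence class at most $12R^2$. For large $n$ we have $2^n>12R^2$, and then $u_{n+2}\in(F_2')^4$. Therefore $u_{n+2}\equiv1$ holds in every group whose commutator subgroup has exponent dividing four. In particular, it holds in all finite quotients of $\Gamma$, and so in $\widehat G$.
\end{proof}

\end{document}
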